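# The Bernstein Theorem and the Elliptic Weingarten Equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fernández, Gálvez and Mira [9] extended Bernstein's theorem to several classes of elliptic Weingarten equations. We extend it to every elliptic Weingarten equation: an entire graph in $\mathbb R^3$ that satisfies one is a plane. We also show that a regular variational problem of linear growth in two variables has only affine entire solutions, unless the gradient range of its integrand is a triangle or a quadrilateral. Both results come from an abstract theorem in which a winding number serves as a discrete Lyapunov function.

## 1. Introduction

Bernstein's theorem [2] says that a minimal graph over the whole plane is flat. It requires no growth condition, and so has no counterpart for harmonic functions. Bers [3] showed that over an exterior domain the gradient of a minimal graph has a finite limit at infinity. Other quasilinear equations with the Bernstein property were found by Bers [4], Finn [11] and Jenkins [15]. Simon [20] proved that every entire graph with quasiconformal Gauss map is a plane.

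The fully nonlinear relatives of the minimal surface equation are the *elliptic Weingarten equations*
$$\kappa_2=g(\kappa_1). \tag{1.1}$$
Here $\kappa_1\ge\kappa_2$ are the principal curvatures, and $g$ is a $C^1$ function on an interval $[\alpha,b)$, $\alpha<b\le\infty$, with $g(\alpha)=\alpha$ and $g'<0$. This includes the customary form $H=f(H^2-K)$ with $f\in C^1([0,\infty))$ and $4tf'(t)^2<1$, where $H$ and $K$ are the mean and Gauss curvatures. Indeed, with $s=\sqrt{H^2-K}$ the principal curvatures are then $f(s^2)\pm s$, whose derivatives in $s$ have opposite signs.

The *Bernstein problem* for (1.1) asks whether planes are the only entire graphs; see Rosenberg and Sa Earp [19], and [9]. For uniformly elliptic equations the answer follows from Simon's theorem. Fernández, Gálvez and Mira [9] gave a positive answer for graphs of bounded curvature, and for a class of non-uniformly elliptic equations in which the curve (1.1) has a horizontal or vertical asymptote. To our knowledge the general case has remained open, already for $g(t)=-\log(1+t)$. We settle it here, together with the analogue of Bers' theorem.

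**Theorem 1.1.** *Let $u$ be a $C^2$ function whose graph satisfies an elliptic Weingarten equation.*

*(i) If $u$ is defined on $\mathbb R^2$, then $u$ is affine.*

*(ii) If $u$ is defined outside a compact set, then $\nabla u$ has a finite limit at infinity.*

*Both conclusions also hold for every graph that satisfies, for some constant $C$,*
$$K\le0,\qquad |H|\le C\big(\sqrt{|K|}+|K|\big). \tag{1.2}$$

Without its last term, (1.2) is Simon's quasiconformality condition. That term allows the ratio of the principal curvatures to be unbounded where the curvature is large.

The proof uses the round sphere only through the fact that its shadow is not a polygon with three or four sides. It therefore also applies to the Euler–Lagrange equation
$$\operatorname{div}\nabla F(\nabla u)=0,\qquad F\in C^2(\mathbb R^2),\quad D^2F>0. \tag{1.3}$$
Nitsche and Nitsche [17] gave a criterion for radial integrands to admit non-affine entire solutions. Bildhauer and Fuchs have studied the Bernstein property when $F$ has linear growth, that is, when $\nabla F$ is bounded. Their results put additional conditions on the solution [5, 7], or take $F(p)=f(|p|)$ with $\int^\infty tf''(t)\,dt<\infty$ [6]. The next theorem has no hypothesis on the growth of $u$ or on the behavior of $D^2F$ at infinity.

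**Theorem 1.2.** *Let $F$ be as in (1.3), and let $N=\nabla F(\mathbb R^2)$.*

*(i) If (1.3) has a non-affine solution $u\in C^2(\mathbb R^2)$, then $N$ is an intersection of at most four half-planes. In particular, if $F$ has linear growth, then $N$ is a triangle or a quadrilateral.*

*(ii) Every open triangle and every open convex quadrilateral is the set $N$ of some smooth $F$ for which (1.3) has a non-affine entire solution.*

For example, every radial integrand of linear growth has the Bernstein property. This includes $|p|-\log(1+|p|)$, for which the integral above diverges.

Our method comes from the Poincaré–Bendixson theorem of van den Berg, Munaò and Vandervorst [1] for the nonlinear Cauchy–Riemann equations, which builds on Fiedler and Mallet-Paret [10]. There the winding number of the difference of two solutions drops at every crossing. It is not bounded below a priori, but once it is bounded along an orbit, the crossings must stop. We apply this idea to the gradients of $u$ and of an affine function, with the radius in the role of time.

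In [1] the lower bound comes from compactness of the space of bounded solutions. No such compactness is available here, and we obtain the bound from a second winding number, which counts tangencies with large spheres. Three further ideas are borrowed. The use of degree for gradient maps goes back to Hartman and Nirenberg [14]. The length–area argument on compact sets of gradients follows De Silva and Savin [8]. The last step adapts Fleming's blow-down argument [12] and the flux inequalities of Jenkins and Serrin [16].

The results of [9] also cover complete multigraphs, which we do not treat. Nor do we decide whether *every* integrand with a triangular or quadrilateral range admits a non-affine entire solution.

Section 2 puts the two equations in a common form and introduces the winding number. Section 3 states the abstract theorem and derives Theorems 1.1 and 1.2 from it. Sections 4 and 5 prove the abstract theorem, and Section 6 supplies two proofs postponed from Section 2.

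## 2. The Weingarten and Euler–Lagrange Equations

We identify $\mathbb R^2$ with $\mathbb C$, so that multiplication by $i$ is a quarter turn. We write $B_r$ for the open disc of radius $r$ about the origin, and $h_Q(a)=\sup_{q\in Q}q\cdot a$ for the support function of a convex set $Q$.

Both equations are conditions on a vector field of the form
$$Y=G(\nabla u),\qquad\text{with}\quad J:=-\det DY. \tag{2.1}$$

For (1.1) take $G(p)=p/\sqrt{1+|p|^2}$. Then $DY$ is the shape operator of the graph for the upward normal, so $\operatorname{div}Y=2H$ and $J=-K$. Reversing the normal amounts to replacing $u$ by $-u$, so we may always use the upward one.

**Proposition 2.1.** *Suppose the graph of $u$ satisfies (1.1) over $\{|x|\ge r_0\}$, where $r_0\ge0$. Then $\alpha=0$, and (1.2) holds on that set.*

The proof is in Section 6.

For (1.3) take $G=\nabla F$. Then $DY=D^2F(\nabla u)D^2u$ has trace zero and is similar to a symmetric matrix, so $J\ge0$. The set $N$ is open and convex, and the recession cone of the epigraph of $F$ is
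$$\mathcal C_F=\{(z,t)\in\mathbb R^2\times\mathbb R:\ t\ge h_N(z)\};$$
see [18, Theorems 13.3 and 26.5]. This cone has interior points exactly when $N$ contains no line. In that case we can pass to linear growth by tilting the vertical axis.

**Proposition 2.2.** *Let $T$ be a linear automorphism of $\mathbb R^3$ such that $(0,0,1)$ is interior to $T\mathcal C_F$. Then $T$ maps the epigraph of $F$ onto the epigraph of a function $\tilde F$ on $\mathbb R^2$ that is as smooth as $F$. Its gradient is bounded, $D^2\tilde F>0$, and $\mathcal C_{\tilde F}=T\mathcal C_F$. If (1.3) has a non-affine entire solution for $F$, then it has one for $\tilde F$.*

This too is proved in Section 6.

Now let $u\in C^2(\mathbb R^2)$. For $r\ge0$ and $p\notin\nabla u(\{|x|=r\})$ define
$$W(r,p)=\frac1{2\pi}\oint_{|x|=r}d\arg(\nabla u-p),$$
with $W(0,p)=0$. This is the winding number of the pair formed by $\nabla u$ and the constant $p$. It need not be bounded below: for $u=\operatorname{Re}e^{x_1+ix_2}$ and $p\ne0$ it tends to $-\infty$ as $r\to\infty$.

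We use the following standard facts about a $C^1$ map $f$ of the plane [13]. The winding number of $f|_{\partial B_r}$ about $p$ is the Brouwer degree $\deg(f,B_r,p)$, and is locally constant in $p$. Almost every $p$ is a regular value, and at a regular value the degree is the sum of the signs of $\det Df$ over the preimages. For continuous $\eta$ with compact support disjoint from $f(\partial B_r)$,
$$\int_{B_r}\eta(f)\det Df\,dx=\int\eta(p)\deg(f,B_r,p)\,dp. \tag{2.2}$$

## 3. The abstract Bernstein Theorem

Let $u\in C^2(\mathbb R^2)$ and $G\in C^1(\mathbb R^2;\mathbb R^2)$, and define $Y$ and $J$ by (2.1). Fix $r_0\ge0$ and put $E=\{|x|\ge r_0\}$. We impose four axioms.

- **(A1)** $L:=\sup|G|$ is finite.
- **(A2)** $DG(p)\xi\cdot\xi>0$ for all $p$ and all $\xi\neq0$.
- **(A3)** $J\ge0$ on $E$.
- **(A4)** $|\operatorname{div}Y|\le C_0(\sqrt J+J)$ on $E$, for some constant $C_0$.

The field $G$ need not be a gradient. By (A2) it is monotone and $\det DG>0$. Hence the closed convex hull $Q$ of $G(\mathbb R^2)$ is a compact set with nonempty interior.

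**Theorem 3.1.** *Under (A1)–(A4), one of the following holds:*

*(i) $\nabla u(x)$ has a finite limit as $|x|\to\infty$;*

*(ii) $|\nabla u(x)|\to\infty$ as $|x|\to\infty$, and $Q$ is a triangle or a quadrilateral.*

*If $r_0=0$, then in case (i) the function $u$ is affine.*

We split the proof into three propositions, each under (A1)–(A4).

**Proposition 3.2.** *We have $\int_EJ\,dx<\infty$, and $\int_{B_R}|\operatorname{div}Y|\,dx=o(R)$ as $R\to\infty$.*

**Proposition 3.3 (Soft version).** *As $|x|\to\infty$, either $\nabla u$ has a finite limit or $|\nabla u|\to\infty$. If the limit is finite and $r_0=0$, then $u$ is affine.*

**Proposition 3.4 (Strong version).** *If $|\nabla u|\to\infty$, then $Q$ is the convex hull of four points.*

Propositions 3.3 and 3.4 give Theorem 3.1, and Proposition 3.2 is used in both. The first two propositions are proved in Section 4 and the third in Section 5.

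*Proof of Theorem 1.1.* In case (ii), multiply $u$ by a cutoff to obtain a function in $C^2(\mathbb R^2)$ that agrees with $u$ on some set $E$. In case (i), take $r_0=0$. By Proposition 2.1 we may assume (1.2) on $E$. Then (A1)–(A4) hold with $G(p)=p/\sqrt{1+|p|^2}$. Since $Q$ is a disc, alternative (i) of Theorem 3.1 holds. ∎

*Proof of Theorem 1.2.* (i) If $N$ contains a line, it is a strip, a half-plane or the plane. Otherwise $\mathcal C_F$ has interior points, and we can choose $T$ as in Proposition 2.2. Apply Theorem 3.1, with $G=\nabla\tilde F$ and $r_0=0$, to a non-affine solution for $\tilde F$. It shows that $\nabla\tilde F(\mathbb R^2)$ is a polygon with three or four sides. So $\mathcal C_{\tilde F}$, and hence $\mathcal C_F$, is generated by at most four vectors. If $(z_j,t_j)$ are the generators of $\mathcal C_F$, then $\overline N=\{q:\ q\cdot z_j\le t_j\text{ for all }j\}$.

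(ii) The function $u=x_1x_2$ solves (1.3) for both
$$F_3(p)=e^{p_1}+e^{p_2}\qquad\text{and}\qquad F_4(p)=\sqrt{1+p_1^2}+\sqrt{1+p_2^2}.$$
The cone $\mathcal C_{F_3}$ is an octant, and $\mathcal C_{F_4}$ is a cone over a square.

Let $P$ be a convex polygon with $k\in\{3,4\}$ sides. The epigraph of $h_P$ is a pointed cone with $k$ edges, and $(0,0,1)$ is in its interior. Any two solid pointed convex cones in $\mathbb R^3$ with $k$ edges are linearly equivalent. This is clear for $k=3$. For $k=4$, scale the generators, taken in cyclic order, so that $w_1+w_3=w_2+w_4$.

Choose $T$ that maps $\mathcal C_{F_k}$ onto the epigraph of $h_P$. Proposition 2.2 gives the required integrand. ∎

## 4. The soft version

Axioms (A1)–(A4) are in force in this section and the next.

**Lemma 4.1.** *For every $M$ there is a constant $C_M$ such that $|D^2u|\le C_M(\sqrt J+J)$ at all points of $E$ where $|\nabla u|\le M$. In particular, $D^2u=0$ at the points of $E$ where $J=0$.*

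*Proof.* Let $S$ be the symmetric part of $DG(\nabla u)$, and put $B=S^{1/2}D^2u\,S^{1/2}$. Then $\operatorname{tr}B=\operatorname{div}Y$. Since $0<\det S\le\det DG$, we also have $0\le-\det B\le J$. The matrix $B$ is symmetric, so
$$|B|^2=(\operatorname{tr}B)^2-2\det B\le(C_0^2+2)(\sqrt J+J)^2.$$
Where $|\nabla u|\le M$, the eigenvalues of $S$ are bounded below by a positive constant. ∎

The next lemma says that $W$ is a discrete Lyapunov function that drops at every crossing.

**Lemma 4.2.** *Let $r_0\le r<r'$, and suppose $W(r,p)$ and $W(r',p)$ are defined. Then $W(r',p)\le W(r,p)$. The inequality is strict if $\nabla u(x)=p$ for some $x$ with $r<|x|<r'$.*

*Proof.* Let $A=\{r<|x|<r'\}$. Choose an open disc $U$ about $p$ on which $W(r,\cdot)$ and $W(r',\cdot)$ are both defined, and therefore constant. By (A2) and (A3), $\det D^2u\le0$ in $A$. So for every regular value $p'\in U$ of $\nabla u$,
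$$W(r,p)-W(r',p)=\#\{x\in A:\ \nabla u(x)=p'\}. \tag{4.1}$$
This proves the inequality.

Suppose equality holds, so that no regular value in $U$ is attained in $A$. Then $\det D^2u=0$ on the open set $A_U=\{x\in A:\nabla u(x)\in U\}$. Otherwise, by the inverse function theorem, $\nabla u(A_U)$ would contain an open set, and hence a regular value.

By Lemma 4.1, $\nabla u$ is locally constant on $A_U$. The set $\{x\in\overline A:\nabla u(x)=p\}$ misses $\partial A$, so it is both open and closed in the connected set $\overline A$. It is not all of $\overline A$, and is therefore empty. ∎

*Proof of Proposition 3.2.* For $t\ge\max(1,4C_0)$ consider the map
$$\Phi_t(x)=x+tY(x).$$
In the Weingarten case, $\Phi_t(x)=y$ means that the graph is tangent above $x$ to a sphere of radius $t$ whose center projects to $y$.

On $E$, axiom (A4) and the inequality $C_0t\sqrt J\le C_0^2+t^2J/4$ give
$$\det D\Phi_t=1+t\operatorname{div}Y-t^2J\le1+C_0^2-\tfrac12t^2J. \tag{4.2}$$
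On $B_{r_0}$ we have $\det D\Phi_t\le C_1t^2$, with $C_1\ge0$ independent of $t$.

Choose a continuous $\eta$ with $0\le\eta\le1$, equal to $1$ on $B_{(1+L)t}$ and supported in $B_{(2+L)t}$. Since $|\Phi_t(x)-x|\le Lt$, the function $\eta(\Phi_t)$ equals $1$ on $B_t$ and vanishes outside $B_{(2+2L)t}$. For the same reason, on every sufficiently large circle $\Phi_t$ winds exactly once around each point of the support of $\eta$. By (2.2) and (4.2),
$$0\le\int\eta\,dy=\int\eta(\Phi_t)\det D\Phi_t\,dx\le \pi r_0^2C_1t^2+\pi(1+C_0^2)(2+2L)^2t^2-\frac{t^2}2\int_{E\cap B_t}J\,dx.$$
Dividing by $t^2$ and letting $t\to\infty$ gives $\int_EJ<\infty$.

For $r_0\le\rho<R$, axiom (A4) and the Cauchy–Schwarz inequality give
$$\int_{B_R}|\operatorname{div}Y|\le\int_{B_\rho}|\operatorname{div}Y|+C_0\sqrt\pi\,R\Big(\int_{|x|>\rho}J\Big)^{1/2}+C_0\int_EJ.$$
Divide by $R$, let $R\to\infty$, and then let $\rho\to\infty$. ∎

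*Proof of Proposition 3.3.* Put $j(r)=\int_{\partial B_r}J\,ds$. This function is integrable on $(r_0,\infty)$, so there are radii $r_0<r_1<r_2<\dots$ with $r_n\to\infty$ and $r_nj(r_n)\to0$.

Let $\Gamma_n$ be the closed curve traced by $\nabla u$ on $\partial B_{r_n}$. By Lemma 4.1, the length of the part of $\Gamma_n$ in $\overline B_M$ is at most
$$C_M\Big(\sqrt{2\pi r_nj(r_n)}+j(r_n)\Big),$$
which tends to zero for each $M$. So if $n$ is large and $\Gamma_n$ meets $B_{M-1}$, then $\Gamma_n$ cannot leave $B_M$, and its whole length is small. After passing to a subsequence we are in one of two cases.

*Case 1: $\Gamma_n$ converges uniformly to a point $p_\infty$.* Given $\varepsilon>0$, choose $m$ so that $\Gamma_n$ lies in the open disc of radius $\varepsilon$ about $p_\infty$ for all $n\ge m$. If $|p-p_\infty|\ge\varepsilon$, then $W(r_n,p)=0$ for all $n\ge m$. By Lemma 4.2, $\nabla u$ does not take the value $p$ on $\{|x|\ge r_m\}$. Hence $\nabla u\to p_\infty$.

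If $r_0=0$, let $p$ differ from $p_\infty$ and from $\nabla u(0)$. Then $W(r_n,p)=0=W(0,p)$ for large $n$, so $p$ is not attained at all. Thus $\nabla u$ takes at most two values, and it is constant.

*Case 2: $\Gamma_n$ eventually leaves every compact set.* We may assume that no $\Gamma_n$ meets $\overline B_1$. Then $W_n=W(r_n,p)$ does not depend on $p\in B_1$, and it is non-increasing in $n$. By (4.1) and the area formula,
$$(W_1-W_n)\int_{B_1}\det DG(p)\,dp=\int_{\{r_1<|x|<r_n,\ |\nabla u|<1\}}J\,dx\le\int_EJ\,dx.$$
So the integers $W_n$ are bounded below, and are eventually constant.

Given $M\ge1$, choose $m$ so that for $n\ge m$ we have $W_n=W_m$ and $\Gamma_n$ misses $\overline B_M$. For $|p|\le M$ and $n\ge m$ it follows that $W(r_n,p)=W_m$. By Lemma 4.2, $|\nabla u|>M$ on $\{|x|\ge r_m\}$. Hence $|\nabla u|\to\infty$. ∎

## 5. The strong version

Throughout this section we assume that $|\nabla u|\to\infty$. We find a level set with four unbounded branches, along each of which the flux of $Y$ is almost maximal. Comparing adjacent branches then determines $Q$.

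### 5.1. Technical lemmas

**Lemma 5.1.** *There is a $p_0$ such that $u-p_0\cdot x$ has a finite, nonempty set of critical points. All of them are nondegenerate saddles, and their critical values are distinct.*

*Proof.* Let $M_0=\max_{|x|\le r_0}|\nabla u|$. The open set $\{|\nabla u|>M_0\}$ lies in $E$ and contains the exterior of a disc. It contains a point with $J>0$, since otherwise Lemma 4.1 would make $\nabla u$ constant on that exterior. By the inverse function theorem and Sard's theorem, $\nabla u$ attains a regular value $p_*$ with $|p_*|>M_0$.

The map $\nabla u$ is proper. So for $p$ near $p_*$, the solutions of $\nabla u(x)=p$ are given by finitely many distinct $C^1$ branches $x_1(p),\dots,x_d(p)$, with $d\ge1$. They lie in $E$, so $\det D^2u<0$ at each of them.

The critical values $c_k(p)=u(x_k(p))-p\cdot x_k(p)$ satisfy $\nabla c_k=-x_k$. For $k\neq l$ the gradient of $c_k-c_l$ therefore never vanishes, and the closed set $\{c_k=c_l\}$ is nowhere dense. Choose $p_0$ outside these sets. ∎

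Replace $u$ by $u-p_0\cdot x$, and $G$ by $G(\cdot+p_0)-G(p_0)$. This changes $Y$ by a constant and translates $Q$. Move one critical point to the origin and subtract a constant, so that $u(0)=0$. The assumption $|\nabla u|\to\infty$ and the estimate $\int_{B_R}|\operatorname{div}Y|=o(R)$ are unaffected. We keep the letter $L$ for the supremum of the new $|G|$.

Now $G(0)=0$ is an interior point of $Q$, so $h:=h_Q$ is positive on the unit circle. Away from the critical points put $\nu=\nabla u/|\nabla u|$.

**Lemma 5.2.** *The set $\{u=0\}$ contains four simple $C^1$ arcs $\gamma_1,\dots,\gamma_4$ of locally finite length. They leave the origin in counterclockwise order, are otherwise disjoint, and tend to infinity. They can be numbered so that the outward unit tangent $\tau$ satisfies $\nu=(-1)^j(-i\tau)$ on $\gamma_j\setminus\{0\}$.*

*Proof.* Near the nondegenerate saddle at the origin, the zero set consists of four $C^1$ arcs that separate sectors of alternating sign. The origin is the only critical point on the zero set. So the rest of that set is a one-dimensional $C^1$ submanifold, closed in $\mathbb R^2\setminus\{0\}$.

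Each of the four arcs therefore either tends to infinity or returns to the origin. A returning arc would be a Jordan curve on which $u=0$, and $u$ would have a local extremum inside it. This is impossible, because all critical points are nondegenerate saddles.

Along each arc, $\nu=\pm i\tau$ with a constant sign. The signs alternate from one arc to the next, because the signs of the sectors do. ∎

**Lemma 5.3.** *For every $\varepsilon>0$ there is a $\rho$ such that $Y\cdot\nu\ge(1-\varepsilon)h(\nu)$ on $\{|x|\ge\rho\}$.*

*Proof.* Given $\delta>0$, choose $p_1,\dots,p_m$ such that the points $G(p_k)$ are $\delta$-dense in $G(\mathbb R^2)$. By monotonicity,
$$(G(p)-G(p_k))\cdot p\ge(G(p)-G(p_k))\cdot p_k\ge-2L|p_k|.$$
Divide by $|p|$ and maximize over $k$ to obtain
$$G(p)\cdot\frac p{|p|}\ge h\Big(\frac p{|p|}\Big)-\delta-\frac{2L\max_k|p_k|}{|p|}.$$
The lemma follows, since $|\nabla u|\to\infty$ and $h$ has a positive minimum on the unit circle. ∎

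### 5.2. Proof of the strong version

*Proof of Proposition 3.4.* Indices are taken modulo $4$. Let $\gamma_j^R$ be the part of $\gamma_j$ from the origin to its first point $Rz_j$ on $\partial B_R$, where $|z_j|=1$. These arcs are disjoint except at the origin, so $z_1,\dots,z_4$ are in counterclockwise order. Thus
$$z_{j+1}=e^{i\theta_j}z_j,\qquad\theta_j>0,\qquad\theta_1+\dots+\theta_4=2\pi.$$
Put $a_j=(-1)^j(-iz_j)$. By Lemma 5.2,
$$\int_{\gamma_j^R}\nu\,ds=Ra_j,\qquad\text{and}\qquad a_{j+1}=e^{i(\theta_j-\pi)}a_j. \tag{5.1}$$
Consider the fluxes $f_j=\int_{\gamma_j^R}Y\cdot\nu\,ds$.

*Step 1: a lower bound.* Fix $\varepsilon\in(0,1)$ and take $\rho$ from Lemma 5.3. The part of $\gamma_j$ in $B_\rho$ has finite length, and $h$ is sublinear. So, with $C_\varepsilon$ independent of $R$,
$$f_j\ge(1-\varepsilon)\int_{\gamma_j^R}h(\nu)\,ds-C_\varepsilon\ge(1-\varepsilon)R\,h(a_j)-C_\varepsilon. \tag{5.2}$$

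*Step 2: an upper bound.* Let $\beta=Y_1dx_2-Y_2dx_1$, so that $d\beta=\operatorname{div}Y\,dx_1\wedge dx_2$. On an oriented curve $\beta=Y\cdot(-i\tau)\,ds$. Hence $f_j=(-1)^j\int_{\gamma_j^R}\beta$.

The arcs $\gamma_j^R$ and $\gamma_{j+1}^R$, together with the counterclockwise circular arc from $Rz_j$ to $Rz_{j+1}$, bound a Jordan domain in $B_R$. The same circular arc and its chord $\sigma_j$, oriented from $Rz_j$ to $Rz_{j+1}$, bound another. Green's theorem on these two domains and Proposition 3.2 give
$$\Big|\int_{\gamma_j^R}\beta+\int_{\sigma_j}\beta-\int_{\gamma_{j+1}^R}\beta\Big|\le2\int_{B_R}|\operatorname{div}Y|=o(R).$$
Let $\overline Y_j\in Q$ be the mean of $Y$ over $\sigma_j$. Then $\int_{\sigma_j}\beta=R\,\overline Y_j\cdot\big(-i(z_{j+1}-z_j)\big)$. Multiplying the previous estimate by $(-1)^j$, we find
$$f_j+f_{j+1}=R\,\overline Y_j\cdot(a_j+a_{j+1})+o(R)\le R\,h(a_j+a_{j+1})+o(R). \tag{5.3}$$

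*Step 3: the limit.* Let $R\to\infty$ along a sequence on which all $a_j$ and $\theta_j$ converge, and keep the same names for the limits. Combining (5.2) with (5.3), and then letting $\varepsilon\to0$, gives
$$h(a_j)+h(a_{j+1})\le h(a_j+a_{j+1}). \tag{5.4}$$
The left side is positive, so $a_{j+1}\neq-a_j$. By (5.1), the limiting angles therefore satisfy $\theta_j-\pi\in(-\pi,\pi)$.

Choose $q_j\in Q$ with $q_j\cdot(a_j+a_{j+1})=h(a_j+a_{j+1})$. By (5.4), $q_j\cdot a_j=h(a_j)$ and $q_j\cdot a_{j+1}=h(a_{j+1})$. By sublinearity, $h(a)=q_j\cdot a$ for every nonnegative combination $a$ of $a_j$ and $a_{j+1}$. In particular this holds on the arc of the unit circle swept out by turning $a_j$ through the angle $\theta_j-\pi$.

These four arcs form a closed path whose total angle is
$$\sum_{j=1}^4(\theta_j-\pi)=-2\pi.$$
They therefore cover the unit circle. Hence $h(a)=\max_jq_j\cdot a$ for all $a$, and $Q$ is the convex hull of $q_1,\dots,q_4$. ∎

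## 6. Proofs of Propositions 2.1 and 2.2

*Proof of Proposition 2.1.* Equation (1.1) implies $\kappa_1\ge\alpha\ge\kappa_2$. Suppose $\alpha>0$. Choose a closed disc $D\subset\{|x|>r_0\}$ with center $y$ and radius $\rho>1/\alpha$, and put $s(x)=-\sqrt{\rho^2-|x-y|^2}$.

The inward derivative of $s$ on $\partial D$ is $-\infty$, so $s-u$ attains its minimum over $D$ at an interior point. There $\nabla u=\nabla s$ and $D^2u\le D^2s$. This gives $\kappa_1\le1/\rho<\alpha$, a contradiction. If $\alpha<0$, the larger principal curvature of the graph of $-u$ is at least $|\alpha|$, and the same argument applies to $-u$.

So $\alpha=0$ and $K\le0$. Let $m$ and $\Lambda$ be the smaller and the larger of $|\kappa_1|$ and $|\kappa_2|$. Then $|K|=m\Lambda$ and $2|H|\le\Lambda$.

Since $g(0)=0$ and $g'(0)<0$, there are $\delta\in(0,b)$ and $c\in(0,1)$ such that $ct\le|g(t)|\le t/c$ on $[0,\delta]$. If $\kappa_1\le\delta$, then $m\ge c\Lambda$, so $\Lambda\le\sqrt{|K|/c}$. If $\kappa_1\ge\delta$, then $m\ge c\delta$ because $g$ is decreasing, so $\Lambda\le|K|/(c\delta)$. Together these give (1.2). ∎

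*Proof of Proposition 2.2.* The cone $T\mathcal C_F$ contains $\{(z,t):t\ge\lambda|z|\}$ for some $\lambda>0$. A closed, nonempty, proper subset of $\mathbb R^3$ that is invariant under adding this smaller cone is the epigraph of a $\lambda$-Lipschitz function on $\mathbb R^2$. This applies to the image under $T$ of the epigraph of $F$, and defines $\tilde F$.

The graph of $\tilde F$ is the image of the graph of $F$, and it has no vertical tangent plane because $\tilde F$ is Lipschitz. So $\tilde F$ is as smooth as $F$. Linear automorphisms preserve convexity, recession cones and nondegeneracy of the second fundamental form. Hence $D^2\tilde F>0$ and $\mathcal C_{\tilde F}=T\mathcal C_F$.

Next we rewrite (1.3) in a form that is invariant under $T$. Composition with a quarter turn interchanges symmetric and trace-free $2\times2$ matrices. So the substitution $P(y)=\nabla u(iy)$ identifies the gradients of entire $C^2$ solutions of (1.3) with the $C^1$ vector fields $P$ on $\mathbb R^2$ such that
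$$\operatorname{div}P=0\qquad\text{and}\qquad\nabla F(P)=\nabla V\ \text{ for some }V\in C^2(\mathbb R^2). \tag{6.1}$$

Given a non-affine solution, define a map $\xi$ from the graph of $V$ to the graph of $F$ by
$$\xi(y,V(y))=(P(y),F(P(y))).$$
The second condition in (6.1) says that the tangent planes at $X$ and at $\xi(X)$ are parallel. Thus $d\xi$ is an endomorphism of that plane, and vertical projection conjugates it to $DP$. The first condition in (6.1) says that $\operatorname{tr}d\xi=0$.

Since $\nabla V$ takes values in $N$, we have $V(y+z)\le V(y)+h_N(z)$. So the epigraph of $V$ is invariant under adding $\mathcal C_F$. As above, $T$ maps the graph of $V$ onto the graph of a function $\tilde V\in C^2(\mathbb R^2)$.

The map $\tilde\xi=T\xi T^{-1}$ sends the graph of $\tilde V$ into the graph of $\tilde F$. It is not constant, it matches points with parallel tangent planes, and $\operatorname{tr}d\tilde\xi=0$. The horizontal part $\tilde P(y)$ of $\tilde\xi(y,\tilde V(y))$ is therefore a non-constant solution of (6.1) for $\tilde F$. It gives a non-affine entire solution of (1.3) for $\tilde F$. ∎
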